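\documentclass[a4paper,12pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lem}{Lemma}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\X{\mathcal{X}}
\def\eps{\varepsilon}
\def\re{\operatorname{Re}}
\def\im{\operatorname{Im}}
\def\diag{\operatorname{diag}}

\begin{document}

\title{On Snowflake Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We find the least dimension of a Euclidean space that contains a bi-Lipschitz copy of a given snowflake of $\R^k$ or of any Carnot group.
For $0<p<1$, the $p$-snowflake of $\R^k$ embeds in $\R^n$ exactly when $n>k/p$, which answers a question going back to P.~Assouad,
and the $p$-snowflake of the Heisenberg group embeds in $\R^5$ exactly when $p>4/5$.
\end{abstract}

\section{Introduction}

In 1904, Helge von Koch described a plane curve without tangents, made of four copies of itself reduced threefold.
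Its natural parametrization changes all distances by the same power law, with exponent $\log3/\log4$.
By varying the angle in the construction one obtains every exponent between $\frac12$ and $1$.
At the exponent $\frac12$ the curve touches itself and fills a triangle.

For a metric space $(X,d)$ and $0<p<1$, the space $(X,d^p)$ is called the \emph{$p$-snowflake} of $X$.
A bi-Lipschitz embedding of this snowflake in $\R^n$ is thus a map $f$ such that, for some constant $C$ and all $x,x'\in X$,
\begin{equation}\label{snow}
 C^{-1}d(x,x')^p\le |f(x)-f(x')|\le C\,d(x,x')^p .
\end{equation}
Assouad \cite{Assouad} proved in 1983 that every doubling space has such an embedding when $n$ is large enough.
For $X=\R^k$ the image has Hausdorff dimension $k/p$, and it is not hard to see that $n$ must be strictly greater than this number.
The following question goes back to the same paper:

\emph{Does the $p$-snowflake of $\R^k$ admit a bi-Lipschitz embedding in $\R^n$ whenever $n>k/p$?}

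Assouad answered it for $k=1$ by means of generalized Koch curves.
The product of $k$ such curves lies in dimension $k(\lfloor1/p\rfloor+1)$, which is never less than $2k$.
David and Toro \cite{DT} reached the dimension $k+1$, but only for $p$ sufficiently close to $1$.

The same question arises for a Carnot group with its Carnot--Carath\'eodory metric, with the Hausdorff dimension $Q$ of the group in place of $k$.
Naor and Neiman \cite{NN} showed that, for any doubling space, the target dimension can be kept bounded as $p\to1$.
Tao \cite{Tao} for the Heisenberg group, and Ryoo \cite{Ryoo} for all Carnot groups, combined a bounded dimension with the optimal order of the constant $C$.
These constructions do not determine the least dimension.

Our starting point is the recent solution of Arnold's problem by Shchepin \cite{Shchepin} and, independently, by Badger and Palmer \cite{BP}.
They map a $k$-dimensional cube onto a $(k+1)$-dimensional one with H\"older exponent $\frac k{k+1}$.
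Following a lattice construction of Stong \cite{Stong}, Shchepin takes the product of $k$ plane zigzag curves and applies the projection
\begin{equation}\label{stong}
 (z_1,\dots,z_k)\mapsto\Bigl(\re z_1,\dots,\re z_k,\ \sum_{i=1}^k2^{i-1}\im z_i\Bigr).
\end{equation}
Each variable has its own zigzag, but all the zigzags share one extra coordinate, in which they control different digits.
This is why $k+1$ dimensions can do the work of $2k$ with no loss in the exponent.

We keep this sharing of digits and replace the sum in \eqref{stong}, which identifies different points, by a composition.
A thin slab is folded along a zigzag in the first variable.
The resulting thicker slab is folded in the second variable, and so on.
We call the result an \emph{Accordion}.
It is injective and wastes only a constant factor of volume.
Folds of this kind are familiar from expanding embeddings of rectangles \cite{Guth}.

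Two difficulties appear when Accordions are iterated.
First, each of them distorts the metric by a constant factor, whereas \eqref{snow} allows no accumulation of such factors.
We remove the accumulated distortion from time to time by corrugations in the manner of Nash \cite{Nash} and Kuiper \cite{Kuiper}.
Corrugations waste volume, but the strict inequality between the dimensions pays for them.
Second, a nonabelian group does not have the global linear coordinates along which to fold.
We therefore fold inside separate charts and accept a large distortion near their boundaries.
The charts are shifted from step to step, as in the coverings of Kolmogorov and Ostrand \cite{Ostrand}, so that each point meets only a few bad steps in a long run.
A bound on the number of bad steps also underlies the H\"older maps of Wenger and Young \cite{WY}.

\begin{theorem}\label{th1}
Let $0<p<1$. The $p$-snowflake of $\R^k$ admits a bi-Lipschitz embedding in $\R^n$ if and only if $n>k/p$.
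The $p$-snowflake of a Carnot group of Hausdorff dimension $Q$ admits one if and only if $n>Q/p$.
\end{theorem}

Thus, for $p$ close to $1$, the least dimension for the Heisenberg group of dimension $2j+1$ is $2j+3$.

We prove a more general statement.
By a \emph{group} we mean $\R^k$ with the Baker--Campbell--Hausdorff product of a nilpotent Lie bracket.
It is \emph{homogeneous} with weights $w_1,\dots,w_k>0$ if the maps $\delta_\lambda=\diag(\lambda^{w_1},\dots,\lambda^{w_k})$, $\lambda>0$, are automorphisms.
A \emph{homogeneous metric} is a left-invariant metric $d$ that induces the usual topology and satisfies $d(\delta_\lambda x,\delta_\lambda x')=\lambda d(x,x')$.

\begin{theorem}\label{th2}
Let $G$ be a homogeneous group whose weights are all greater than $1$, and let $d$ be a homogeneous metric on it.
Then $(G,d)$ admits a bi-Lipschitz embedding in $\R^n$ if and only if $w_1+\dots+w_k<n$.
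\end{theorem}

Theorem \ref{th1} follows by giving the $j$th layer of a Carnot group the weight $j/p$.
Theorem \ref{th2} also covers the metrics $\sum|x_i-x_i'|^{p_i}$ on $\R^k$, $0<p_i<1$, for which the condition is $\sum1/p_i<n$.

\section{Accordion}

\subsection{Slabs and fields.}

\paragraph{Slabs.}
Fix $n>k$, put $c=n-k$, and write points of $\R^n$ as $z=(x,y)$ with $x\in\R^k$, $y\in\R^c$.
The \emph{slab} and the \emph{inner slab} are
$$S=\R^k\times[-1,1]^c,\qquad S'=\R^k\times[-\tfrac12,\tfrac12]^c .$$
The set $\R^k\times\{0\}$ is the \emph{core}.
An \emph{embedding} of a slab is a smooth injective map with invertible differential.

\paragraph{Distortion.}
A \emph{field} is a smooth function $B$ whose values are invertible square matrices.
Its \emph{distortion} at $z$ is
$$\kappa(B,z)=\max\bigl(\|B(z)\|,\ \|B(z)^{-1}\|,\ \|DB(z)\|\bigr)\ge1,$$
where $\|DB\|$ is the largest operator norm of a derivative of $B$ along a unit vector.
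We put $\kappa(B)=\sup_z\kappa(B,z)$.
The \emph{pullback} of $B$ by an embedding $\Phi$ is $\Phi^*B=(B\circ\Phi)\,D\Phi$.
Thus $\Phi^*(DF)=D(F\circ\Phi)$ and $(\Phi\circ\Psi)^*B=\Psi^*\Phi^*B$.

\begin{lem}\label{chain}
For $\tau\ge1$ we have $\kappa(\tau\Phi^*B,z)\le2\,\kappa(B,\Phi(z))\,\kappa(\tau D\Phi,z)^2$.
\end{lem}
\begin{proof}
Denote the two distortions on the right by $\kappa_1,\kappa_2$.
The matrix $\tau\Phi^*B$ and its inverse have norms at most $\kappa_1\kappa_2$.
By the product rule, its derivative has norm at most $\kappa_1\kappa_2^2/\tau+\kappa_1\kappa_2$.
\end{proof}

\paragraph{Tame families.}
A family of maps $A_s$, $s\in[0,1]$, of a strip or a slab is called \emph{tame} if:
\begin{itemize}
\item $A_s(z)$ is smooth in $(s,z)$, and $A_0$ is linear;
\item $A_s-A_0$ is bounded, together with its derivatives in $(s,z)$ of orders one and two;
\item $|A_s(z)-A_s(z')|\ge\mu|z-z'|$ for some $\mu>0$ and all $s,z,z'$.
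\end{itemize}
A composition of tame families is tame.
The bounds in this definition may depend on the family.

\subsection{Folding.}

\paragraph{One zigzag.}
\begin{lem}\label{zigzag}
There is an absolute constant $C_0\ge2$ such that for every $\Lambda\ge C_0$ there is a tame family
$$\zeta_s\colon\R\times[-1,1]\to\R\times[-C_0\Lambda,C_0\Lambda]$$
with $\zeta_0(u,v)=(u/\Lambda,v)$ and $\kappa(D\zeta_1)\le C_0$.
\end{lem}
\begin{proof}
Fix a square wave with smoothly rounded corners.
This is a simple curve $\gamma$, parametrized by arc length, with $\gamma(u+P)=\gamma(u)+(P',0)$, where $P,P'>0$.
It meets the horizontal axis twice per period and is vertical near the crossings.
Let $\nu$ be its left unit normal.
After enlarging the curve once, we may assume that $\gamma(u)+v\nu(u)$ embeds the strip $|v|\le1$, and that the image meets the axis only along the normal segments at the crossings.

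Cut the plane along the axis, move the two halves a distance $l\ge0$ apart, and bridge every cut in the strip by a vertical rectangle of length $l$.
We obtain an embedding $\zeta_1$ of the strip such that
$$\zeta_1(u+P+2l,v)=\zeta_1(u,v)+(P',0).$$
It is an isometry near each inserted rectangle, so its distortion does not depend on $l$.
Choose $l$ with $P+2l=\Lambda P'$.
For a suitable $C_0$ this is possible for all $\Lambda\ge C_0$, and the image lies in the open strip of half-width $C_0\Lambda$.

Both $\zeta_0$ and $\zeta_1$ descend to orientation-preserving embeddings of annuli
$$(\R/\Lambda P'\Z)\times[-1,1]\to(\R/P'\Z)\times(-C_0\Lambda,C_0\Lambda),$$
whose middle circles are essential and homotopic.
Homotopic essential simple closed curves on a surface are isotopic \cite[Proposition 1.10]{FM}, and closed tubular neighborhoods are unique up to isotopy \cite[Chapter 4]{Hirsch}.
Hence the two embeddings are smoothly isotopic.
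Lift the isotopy starting from $\zeta_0$.
It ends at a horizontal translate of $\zeta_1$, which we take as the new $\zeta_1$.
The lifted family is tame by periodicity and compactness.
\end{proof}

\paragraph{Sharing the extra coordinates.}
The next lemma is our substitute for \eqref{stong}.
In its proof, the variable $x_i$ uses the scales between $a_{i-1}$ and $a_i$ of each extra coordinate, that is, its own block of digits.

\begin{lem}\label{accordion}
There is $K_0\ge2$, depending only on $n$, with the following property. Suppose that
\begin{equation}\label{room}
 \Lambda_1,\dots,\Lambda_k\ge K_0,\qquad \tau\ge(K_0\Lambda_1\cdots\Lambda_k)^{1/c},\qquad
 \Delta=\diag(\tau\Lambda_1,\dots,\tau\Lambda_k).
\end{equation}
Then there is a tame family $A_s\colon S\to S'$ such that
$$A_0(x,y)=(\Delta^{-1}x,\,y/\tau),\qquad\kappa(\tau DA_1)\le K_0 .$$
\end{lem}
\begin{proof}
Take $K_0\ge2^cC_0^{kc}$. Put $a_0=1$ and $a_i=C_0\Lambda_i^{1/c}a_{i-1}$.
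For $i=1,\dots,k$ in turn, and for each $j=1,\dots,c$, apply in the plane of $(x_i,y_j)$ the map
$$(u,v)\mapsto a_{i-1}\,\zeta_s(u/a_{i-1},v/a_{i-1}),$$
where $\zeta_s$ is taken with $\Lambda=\Lambda_i^{1/c}$. The other coordinates are left unchanged.
This map takes the region $|y_j|\le a_{i-1}$ into the region $|y_j|\le a_i$.
For $s=1$ its differential has distortion at most $C_0$, because $a_{i-1}\ge1$.

Let $A_s$ be the composition of these $kc$ maps, divided by $\tau$.
It is a tame family with the required $A_0$.
Its image lies in $S'$, since $a_k^c=C_0^{kc}\Lambda_1\cdots\Lambda_k\le(\tau/2)^c$.
By Lemma \ref{chain}, $\kappa(\tau DA_1)$ is bounded in terms of $n$ alone, and we take $K_0$ above this bound.
\end{proof}

We call $A_1$ the \emph{Accordion}.

\section{Accordion on a group}

\subsection{Almost flat groups.}

\paragraph{Frames.}
Let $H$ be a group. We write $S_H$ and $S'_H$ for the slabs regarded as subsets of the group $H\times\R^c$.
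Extend the standard basis at the origin to a left-invariant frame, declare the frame orthonormal, and denote the Riemannian distance by $\rho$.
From now on, differentials are written as matrices in these frames, and $D$ denotes differentiation along them.
Lemma \ref{chain} remains valid with the same proof.
Left translations have differential equal to the identity matrix.

For a positive diagonal matrix $\Delta$, let $\Delta H$ be the group for which $\Delta\colon H\to\Delta H$ is an isomorphism.
The differential of this isomorphism is the constant matrix $\Delta$.
A number $t>0$ is identified with the scalar matrix.

\paragraph{Drift.}
An embedding $\Phi\colon S_{\Delta H}\to S_H$ has \emph{drift} at most $\theta$ if, for all $x$ and $y$, the $H$-component of $\Phi(\Delta x,y)$ is within distance $\theta$ of $x$.
All matrices $\Delta$ below have diagonal entries at least $1$.
Hence $\Delta^{-1}$ does not increase distances, and the drift of a composition is at most the sum of the drifts.

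\paragraph{Flatness.}
A group is \emph{$\eta$-flat} if its bracket satisfies $|[u,v]|\le\eta|u||v|$.
If $H$ is $\eta$-flat, then $\Delta H$ is $\eta\|\Delta\|\|\Delta^{-1}\|^2$-flat.
In particular, $tH$ is as flat as we wish for large $t$.
The words ``for sufficiently flat $H$'' mean ``for all $\eta$-flat $H$'', where $\eta>0$ depends only on the numerical parameters and tame families already fixed.

The \emph{chart centered at} $q\in H$ is the parametrization $x\mapsto q\cdot x$.
On a ball $|x|\le r$ of fixed radius, as $\eta\to0$, the product tends to addition with all derivatives.
So the frame tends to the coordinate frame with all derivatives, and the ratio of $\rho$ to the Euclidean distance tends to $1$.
Consequently, for maps between such balls with given bounds on two derivatives, frame derivatives and coordinate derivatives of orders one and two differ by $o(1)$, uniformly.
We use this to compute in charts as in Euclidean space.

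\subsection{Cutoff functions.}

\begin{lem}\label{cutoff}
There is an integer $N$, depending only on $k$, with the following property.
For every integer $M\ge1$ and every $R\ge1$, each sufficiently flat group $H$ carries $M$ families $\X_1,\dots,\X_M$ of smooth functions $\chi\colon H\to[0,1]$ such that:
\begin{enumerate}
\item the supports have diameter at most $12RM$, and the supports within one family are at distance at least $R$ from each other;
\item the first and second derivatives of each $\chi$ are at most $N/R$;
\item for each $x\in H$, all but at most $N$ of the families contain a function equal to $1$ on the ball of radius $R/5$ about $x$.
\end{enumerate}
\end{lem}
\begin{proof}
Put $r=3RM$ and $r_j=r+3Rj\le2r$. Let $q_1,q_2,\dots$ be a maximal $r$-separated set in $H$.
For each $j$, partition $H$ into cells by assigning $x$ to the first $q_l$ with $\rho(x,q_l)\le r_j$.
The cells have diameter at most $4r$.

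If the $R$-ball about $x$ is not contained in one cell of the $j$th partition, then $|\rho(x,q_l)-r_j|\le R$ for some $l$.
Each $l$ can do this for at most one $j$, and only if $\rho(x,q_l)\le3r$.
In the chart centered at $x$, such points $q_l$ lie in the Euclidean ball of radius $4r$ and are $r/2$-separated.
There are at most $17^k$ of them.

For a cell $E$, let $E^\circ$ be the set of points whose $R$-balls lie in $E$.
For distinct cells of one partition, these sets are at distance at least $2R$.
In a chart centered in $E$, mollify the indicator of the $R/3$-neighborhood of $E^\circ$ at the scale $R/10$.
The resulting function equals $1$ on the $R/5$-neighborhood of $E^\circ$ and is supported in its $R/2$-neighborhood.
Its first two derivatives are at most $C(k)/R$.
Let $\X_j$ consist of the nonzero functions obtained from the $j$th partition.
\end{proof}

\subsection{Multiple Accordion.}

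Put $K_*=9K_0^2$. The point of the next lemma is that this constant does not depend on $\tau$ and $\Delta$.

\begin{lem}\label{multiple}
Let $\tau$ and $\Delta$ satisfy \eqref{room}.
For every sufficiently large $M$ and every sufficiently flat $H$, there is an embedding $Z\colon S_{\Delta^MH}\to S'_H$ of finite drift such that
$$\kappa(\tau^MDZ)\le K_*^M .$$
\end{lem}
\begin{proof}
Fix the family $A_s$ of Lemma \ref{accordion} and a bound $\theta$ for $|A_s-A_0|$.
Take the functions of Lemma \ref{cutoff} with a large $R>10\theta M$, and put $H_j=\Delta^jH$.
We say that a point $(\Delta^jx,y)\in S_{H_j}$ lies \emph{over} $x\in H$.

Let $\chi\in\X_j$, and let $q$ be a point of its support.
In the charts centered at $\Delta^jq\in H_j$ and $\Delta^{j-1}q\in H_{j-1}$, define
$$Z^\chi(x,y)=A_{s(x)}(x,y),\qquad s(x)=\chi(q\cdot\Delta^{-j}x).$$
This is a map $S_{H_j}\to S'_{H_{j-1}}$.
Since $A_0$ is a homomorphism, $Z^\chi$ equals $A_0$ in the original coordinates at all points not lying over the support of $\chi$.

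The first two coordinate derivatives of $s$ are at most $2N/R$. By tameness, in the charts,
$$|Z^\chi(z)-Z^\chi(z')|\ge\Bigl(\mu-\frac{2N}R\sup|\partial_sA_s|\Bigr)|z-z'|\ge\frac\mu2|z-z'|$$
for large $R$. So $Z^\chi$ is an embedding.
The distortion of $\tau DZ^\chi$, computed in coordinates, is at most a number $K'$ depending only on the family $A_s$, and not on $M$ or $R$.
It is at most $K_0$ at points near which $s=1$.
For sufficiently flat $H$, these bounds hold in the frames with $2K'$ and $2K_0$, and the drift of $Z^\chi$ is at most $2\theta$.

Define $Z_j$ to be $Z^\chi$ over the support of each $\chi\in\X_j$, and $A_0$ elsewhere.
Two points lying over different supports have different images, because $R>4\theta$.
On any other pair of points, $Z_j$ agrees with a single one of the embeddings $Z^\chi$ or $A_0$.
Hence $Z_j$ is an embedding. Put $Z=Z_1\circ\dots\circ Z_M$. Its drift is at most $2\theta M$.

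Let $z_M$ lie over $x$, and put $z_{j-1}=Z_j(z_j)$.
All the points $z_j$ lie over points within distance $2\theta M<R/5$ of $x$.
By Lemma \ref{cutoff}, $\kappa(\tau DZ_j,z_j)\le2K_0$ for all but at most $N$ indices $j$.
Applying Lemma \ref{chain} to $Z_1,\dots,Z_M$ in turn, we get
$$\kappa(\tau^MDZ,z_M)\le\prod_{j=1}^M2\,\kappa(\tau DZ_j,z_j)^2\le(8K_0^2)^M(8K'^2)^N .$$
For large $M$ this is at most $K_*^M$.
\end{proof}

\section{Corrugation}

In this section we reduce a distortion $K\ge2$ to a constant depending only on $n$, by a change of scale that is polynomial in $K$.
The letter $C$ denotes constants depending only on $n$, possibly different at each occurrence.
The sign $\asymp$ means equality up to such a factor.
The group $H$ is assumed sufficiently flat in terms of $n$ and $K$.

\subsection{Straightening.}

\paragraph{Core metric.}
The \emph{core metric} of a field $B$ on $S_H$ is the quadratic form
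$$g_B(x,\xi)=|B(x,0)(\xi,0)|^2,\qquad \xi\in\R^k .$$

\paragraph{Smoothing.}
Let $\kappa(B)\le K$. The matrix $B^TB$ has eigenvalues in $[K^{-2},K^2]$ and is $2K^2$-Lipschitz.
Take a standard mollifier $\varphi$ of radius $K^{-7}$ and put
$$\bar g(x)=\int_H(B^TB)(u,0)\,\varphi(u^{-1}x)\,du ,$$
where $du$ is Lebesgue measure, which is a Haar measure.
As a quadratic form on $\R^n$, $\bar g(x)$ is within a factor of $2$ of $v\mapsto|B(x,0)v|^2$.
Its first two derivatives are at most $K^C$, since they fall on $\varphi$.
The same bounds hold for vectors obtained from $\bar g$ by Gram--Schmidt orthogonalization of the standard basis, taken in any fixed order.

\begin{lem}\label{straight}
Let $\kappa(B)\le K$. There are $\eps\in[K^{-C},1]$ and an embedding $U\colon S_H\to S_H$ of drift at most $1$, fixing the core pointwise, such that $B'=U^*B$ satisfies $\kappa(B')\le K^C$ and
\begin{equation}\label{split}
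 |B'(x,0)(\xi,\omega)|^2\asymp g_B(x,\xi)+\eps^2|\omega|^2 .
\end{equation}
\end{lem}
\begin{proof}
Orthonormalize the standard basis with respect to $\bar g(x)$.
The last $c$ vectors are the columns of a matrix $\binom{P(x)T(x)}{T(x)}$, where $T$ is an invertible $c\times c$ matrix.
The matrices $P,T,T^{-1}$ and their first two derivatives are at most $K^C$.
Put $U=U_2\circ U_1$, where
$$U_1(x,y)=(x,\ \eps T(x)y),\qquad U_2(x,y)=\bigl(x\cdot(P(x)y),\ y\bigr).$$
Take for $\eps$ a sufficiently large negative power of $K$.
Then every $y$ occurring in the image of $U_1$ lies in $[-1,1]^c$.
Moreover, for such $y$ the map $x\mapsto x\cdot(P(x)y)$ moves points by at most $1$ and has differential within $\frac12$ of the identity.
It is a proper local diffeomorphism of $\R^k$, hence a diffeomorphism.
So $U$ is injective.

The matrices $DU_1$ and $DU_2$ are block triangular, and the inverses of their diagonal blocks are at most $K^C$.
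Thus $\kappa(DU)\le K^C$, and Lemma \ref{chain} bounds $\kappa(B')$.
On the core,
$$DU(\xi,\omega)=(\xi,0)+\eps(PT\omega,T\omega).$$
The two summands are $\bar g$-orthogonal, and the second has $\bar g$-length $\eps|\omega|$. This gives \eqref{split}.
\end{proof}

\subsection{Waves.}

\paragraph{The sine curve.}
For $a\ge0$ and $b>0$, let $\ell$ be the length of one period of the curve $\sigma\mapsto(b\sigma,\,a\sin2\pi\sigma)$.
The inequalities of Minkowski and Cauchy--Schwarz give
\begin{equation}\label{length}
 16a^2\le\ell^2-b^2\le2\pi^2a^2 .
\end{equation}
Parametrize the curve with constant speed, that is, by
$$t(\sigma)=\frac1\ell\int_0^\sigma\sqrt{b^2+4\pi^2a^2\cos^22\pi u}\;du ,$$
and write it as $t\mapsto(bt+\alpha(t),\,\beta(t))$.
The functions $\alpha,\beta$ are smooth in $(t,a,b)$, have period $1$ in $t$, and vanish when $a=0$.
Their derivatives in $t$ satisfy
\begin{equation}\label{speed}
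 (b+\alpha')^2+\beta'^2=\ell^2 .
\end{equation}
If $a,b,1/b\le K^C$, then $dt/d\sigma$ lies between $K^{-C}$ and $K^C$.
Differentiating the inverse function, we find that $b+\alpha'\ge K^{-C}$, and that $\alpha,\beta$ and their first two derivatives in $(t,a,b)$ are at most $K^C$.

\paragraph{One corrugation.}
Fix the families of Lemma \ref{cutoff} with $M=N+1$ and $R=1$, and let $\chi_j$ be the sum of the functions in $\X_j$. Then
\begin{equation}\label{cover}
 1\le\chi_1^2+\dots+\chi_{N+1}^2\le N+1 .
\end{equation}

\begin{lem}\label{wave}
Let $\kappa(B)\le K$, $0\le a_0\le K$, $1\le i\le k$ and $1\le j\le N+1$.
There is an embedding $W\colon S_H\to S_H$ of drift at most $2$ such that $B'=W^*B$ satisfies $\kappa(B')\le K^C$ and
$$g_{B'}(x,\xi)\asymp g_B(x,\xi)+a_0^2\,\chi_j(x)^2\,\xi_i^2 .$$
\end{lem}
\begin{proof}
First apply Lemma \ref{straight}, which does not change the core metric.
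After replacing $K$ by $K^C$, we may assume that $B$ itself satisfies \eqref{split}.
It remains to construct $W$ with drift at most $1$.

Restrict the smoothed form $\bar g(x)$ of this field to $\R^k$.
Let $e(x)$ be the $\bar g$-unit vector that is $\bar g$-orthogonal to the hyperplane $\xi_i=0$ and has positive $i$th coordinate.
Denote this coordinate by $1/b(x)$.
The quantities $e,b,1/b$ and their first two derivatives are at most $K^C$.
The vector $\xi-b\xi_ie$ lies in the hyperplane, so for every real $u$
\begin{equation}\label{pyth}
 \bar g(\xi+u\xi_ie)=\bar g(\xi)+\bigl((b+u)^2-b^2\bigr)\xi_i^2 .
\end{equation}

For each function in $\X_j$, take a chart centered in its support. Over this support put
$$W(x,y)=\bigl(x+h\alpha\,e(x),\ \ y/2+h\eps^{-1}\beta\,\omega_0\bigr),\qquad \omega_0=(1,0,\dots,0),$$
where $\alpha$ and $\beta$ are evaluated at $t=x_i/h$, $a=a_0\chi_j(x)$, $b=b(x)$.
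Elsewhere put $W(x,y)=(x,y/2)$.
The pieces fit together smoothly, because $\alpha=\beta=0$ when $a=0$. We have
\begin{equation}\label{dW}
 DW(\xi,\omega)=\bigl(\xi+\alpha'\xi_ie,\ \ \omega/2+\eps^{-1}\beta'\xi_i\omega_0\bigr)+\bigl(O(hK^C)+o(1)\bigr)|\xi| .
\end{equation}
Here $C$ does not depend on $h$, and $o(1)$ is the error of passing from coordinates to frames.

The linear map $\xi\mapsto\xi+\alpha'\xi_ie$ has norm at most $K^C$ and determinant $1+\alpha'/b\ge K^{-C}$.
Take for $h$ a sufficiently large negative power of $K$.
Then $W$ maps the slab into itself and has drift at most $1$.
Its first component depends only on $x$ and is a proper local diffeomorphism of $\R^k$, hence a diffeomorphism.
So $W$ is an embedding, and $\kappa(DW)\le K^C$. Lemma \ref{chain} bounds $\kappa(B')$.

The point $W(x,0)$ is within $hK^C$ of $(x,0)$, and $B$ is $K$-Lipschitz.
By \eqref{dW}, the vector $B'(x,0)(\xi,0)$ therefore differs by $(O(hK^C)+o(1))|\xi|$ from
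$$B(x,0)\bigl(\xi+\alpha'\xi_ie,\ \eps^{-1}\beta'\xi_i\omega_0\bigr).$$
By \eqref{split}, \eqref{pyth} and \eqref{speed}, the squared length of the latter vector is comparable to
$$\bar g(\xi+\alpha'\xi_ie)+\beta'^2\xi_i^2=\bar g(\xi)+(\ell^2-b^2)\xi_i^2 .$$
This is at least $K^{-C}|\xi|^2$, so the error is negligible for small $h$ and flat $H$.
Now \eqref{length} completes the proof.
\end{proof}

\subsection{Removing the distortion.}

\begin{lem}\label{reset}
There are $K_1\ge2$ and $m\ge1$, depending only on $n$, with the following property.
Let $K\ge2$, let $H$ be sufficiently flat, and let $B$ be a field on $S_H$ with $\kappa(B)\le K$.
Then there is an embedding $V\colon S_{K^mH}\to S_H$ of drift at most $K_1$ such that
$$\kappa(K^{m-1}V^*B)\le K_1 .$$
\end{lem}
\begin{proof}
Apply Lemma \ref{wave} once for each of the $k(N+1)$ pairs $(i,j)$, always with $a_0$ equal to the original $K$.
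Then apply Lemma \ref{straight}.
The number of steps depends only on $n$.
So their composition $V_0$ has drift at most $C$, and $B'=V_0^*B$ satisfies $\kappa(B')\le K^C$.
Since $g_B(x,\xi)\le K^2|\xi|^2$, it follows from \eqref{cover} that
$$|B'(x,0)(\xi,\omega)|^2\asymp K^2|\xi|^2+\eps^2|\omega|^2,\qquad K^{-C}\le\eps\le1 .$$

Put $V_1(x,y)=(K^{-m}x,\ K^{1-m}\eps^{-1}y)$.
For large $m$ this is an embedding $S_{K^mH}\to S_H$ of zero drift. Let $V=V_0\circ V_1$. Then
$$B''=K^{m-1}V^*B=(B'\circ V_1)\,\diag(K^{-1}I_k,\ \eps^{-1}I_c).$$
Hence $|B''v|\asymp|v|$ on the core, and $\|DB''\|\le K^{C-m}$ everywhere, with constants independent of $m$.
Every point of the slab is within distance $\sqrt c$ of the core.
As $K\ge2$, a choice of $m$ depending only on $n$ gives $\|DB''\|\le1$ and $|B''v|\asymp|v|$ on the whole slab.
\end{proof}

\section{Parametrization of the snowflake}

\subsection{Construction.}

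Let $G$ and $d$ be as in Theorem \ref{th2}, and suppose that $\sum w_i<n$. In particular, $n>k$.
The maps $\delta_\lambda$ commute with scalars, so we may replace $G$ by the isomorphic homogeneous group $tG$, transporting $d$ to it.
Thus $G$ may be assumed as flat as we wish, with the same weights.
Note that $\delta_\lambda G=G$.

\begin{lem}\label{step}
If $G$ is sufficiently flat, there are $\lambda\ge2$ and $\theta>0$ with the following property.
For every field $B$ on $S_G$ with $\kappa(B)\le K_1$, there is an embedding $\Phi\colon S_{\delta_\lambda G}\to S'_G$ of drift at most $\theta$ such that $\kappa(\lambda\Phi^*B)\le K_1$.
\end{lem}
\begin{proof}
Put $J=K_*^3$. The numbers $K_0,K_1,J,m$ depend only on $n$. For $L\ge2$ put
$$\tau=LJ^{1-m},\qquad\Lambda_i=L^{w_i-1}/J,\qquad\text{so that}\quad\Delta=J^{-m}\delta_L .$$
Since $w_i>1$ and $\sum(w_i-1)<c$, conditions \eqref{room} hold for large $L$. Fix such an $L$.
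Next fix $M$ so large that Lemma \ref{multiple} applies and $2K_1\le K_*^M$.
Put $K=J^M$ and $\lambda=L^M$.
Finally, let $G$ be so flat that Lemma \ref{multiple} applies to $G$ and Lemma \ref{reset} applies to $\Delta^MG$ with this $K$.

Take $Z$ from Lemma \ref{multiple}; it does not depend on $B$. By Lemma \ref{chain},
$$\kappa(\tau^MZ^*B)\le2K_1K_*^{2M}\le K .$$
Apply Lemma \ref{reset} to this field and put $\Phi=Z\circ V$.
Since $K^{m-1}\tau^M=\lambda$ and $K^m\Delta^M=\delta_\lambda$, the map $\Phi$ has the required domain and distortion.
Its drift exceeds that of $Z$ by at most $K_1$.
\end{proof}

\begin{lem}\label{local}
If $\sum w_i<n$, then $(G,d)$ admits a bi-Lipschitz embedding in $\R^n$.
\end{lem}
\begin{proof}
Start with the constant field $B_0=I$ and apply Lemma \ref{step} repeatedly, putting $B_j=\lambda\Phi_j^*B_{j-1}$.
Let $F_j=\Phi_1\circ\dots\circ\Phi_j$, with $F_0$ the identity. These are embeddings of $S_G$ in itself, and $B_j=\lambda^jDF_j$. Hence
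\begin{equation}\label{two}
 K_1^{-1}\lambda^{-j}|v|\le|DF_j\,v|\le K_1\lambda^{-j}|v| .
\end{equation}
The slab is geodesically convex in $G\times\R^c$, so $F_j$ is $K_1\lambda^{-j}$-Lipschitz for $\rho$.

Write $\delta=\delta_\lambda$. For $x\in G$ consider the compact sets
$$T_j(x)=\{(u,y)\in S'_G\mid\rho(u,\delta^jx)\le2\theta\}.$$
The map $\delta^{-1}$ is $\frac12$-Lipschitz for $\rho$, and the drifts are at most $\theta$.
So $\Phi_{j+1}(T_{j+1}(x))\subset T_j(x)$.
The sets $F_j(T_j(x))$ therefore decrease, and their diameters tend to zero.
Let $f(x)$ be their common point.

Both $d$ and $\rho$ are left-invariant and have compact closed balls. Hence there are $r,r'>0$ such that
$$r\le d(u,u')\le\lambda r\quad\Longrightarrow\quad4\theta+1\le\rho(u,u')\le r' .$$
Let $0<d(x,x')\le r$, and choose $j\ge0$ with $r\le\lambda^jd(x,x')\le\lambda r$.
Write $f(x)=F_j(z)$ and $f(x')=F_j(z')$ with $z\in T_j(x)$, $z'\in T_j(x')$. Then
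$$1\le\rho(z,z')\le r'+4\theta+\sqrt c .$$
The upper bound gives $\rho(f(x),f(x'))\le K_1(r'+4\theta+\sqrt c)\lambda^{-j}$.

The closed ball of radius $\frac12$ about $z$ lies in $S_G$ and does not contain $z'$.
Since $F_j$ is injective, every path from $f(x)$ to $f(x')$ leaves the image of the corresponding open ball.
The part before the first exit lifts to a path from $z$ to the boundary sphere, of length at least $\frac12$.
By \eqref{two}, $\rho(f(x),f(x'))\ge\lambda^{-j}/(2K_1)$.

Thus $f$ is bi-Lipschitz on the $d$-ball of radius $r/2$ about the origin.
The image of this ball is bounded, and on bounded sets $\rho$ is comparable to the Euclidean distance of $\R^n$.
The maps
$$x\mapsto t\,\bigl(f(\delta_{1/t}x)-f(0)\bigr)\in\R^n$$
are therefore bi-Lipschitz on the balls of radius $tr/2$, with a constant independent of $t$.
By the Arzel\`a--Ascoli theorem, they converge along a sequence $t\to\infty$ to a bi-Lipschitz embedding of the whole group.
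\end{proof}

\subsection{Necessity.}

The converse is a standard porosity argument, included for completeness.

\begin{lem}\label{necessary}
If $(G,d)$ is as in Theorem \ref{th2} and admits a bi-Lipschitz embedding $f$ in $\R^n$, then $w=\sum w_i<n$.
\end{lem}
\begin{proof}
The Haar measure of a $d$-ball of radius $s$ is proportional to $s^w$.
So the unit ball contains an $s$-separated set of at least $s^{-w}$ points.
Their images lie in a fixed cube and are separated by a constant multiple of $s$.
Hence $w\le n$, and so $k<n$.

Suppose there is an integer $l\ge2$ such that every coordinate cube, when divided into $l^n$ equal cells, has a cell disjoint from $f(G)$.
Then the part of $f(G)$ in the fixed cube is covered by $(l^n-1)^j$ cells of the $j$th subdivision.
For $s=l^{-j}$, each such cell contains a bounded number of the above points.
Letting $j\to\infty$, we get $l^w\le l^n-1$, so $w<n$.

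Otherwise, for every $l$ there is a cube, of side $t_l$, all of whose $l^n$ cells meet $f(G)$.
Choose a point $f(q_l)$ in it. The maps
$$x\mapsto\bigl(f(q_l\cdot\delta_{t_l}x)-f(q_l)\bigr)/t_l$$
fix the origin and have the same bi-Lipschitz constant as $f$.
Along a subsequence they converge to a bi-Lipschitz embedding, and the rescaled cubes converge to a unit cube contained in its image.
The inverse map embeds an $n$-dimensional cube topologically in $\R^k$, contrary to invariance of domain.
\end{proof}

Lemmas \ref{local} and \ref{necessary} prove Theorem \ref{th2}, and with it Theorem \ref{th1}.

\section{Conclusion.}

Theorem \ref{th1} gives explicit dimensions in the embedding theorem of Bonk and Schramm \cite{BS} for noncompact symmetric spaces of rank one.
Such a space has horospherical coordinates $(x,s)\in G\times(0,\infty)$, where $G$ is a Carnot group of some Hausdorff dimension $Q$.
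After normalization its distance is
$$2\log\frac{\max(d(x,x'),s,s')}{\sqrt{ss'}}+O(1).$$
Take $Q/(Q+1)<p<1$ and a map $f\colon G\to\R^{Q+1}$ satisfying \eqref{snow}.
Then $(x,s)\mapsto(f(x),s^p)$ maps the symmetric space into the real hyperbolic space of dimension $Q+2$ and multiplies distances by $p$, up to a bounded additive error.
For the complex hyperbolic plane this dimension is $6$.

Our construction optimizes only the dimension.
We do not know whether the bounds of \cite{Tao,Ryoo} for the bi-Lipschitz constant can be attained in the least dimension.

\begin{thebibliography}{99}

\bibitem{Assouad} P. Assouad, \emph{Plongements lipschitziens dans $\R^n$}, Bull. Soc. Math. France 111 (1983), 429--448.

\bibitem{BP} M. Badger, K. Palmer, \emph{Space-filling surfaces: sharp H\"older continuous parameterizations from squares to cubes}, arXiv:2608.21246.

\bibitem{BS} M. Bonk, O. Schramm, \emph{Embeddings of Gromov hyperbolic spaces}, Geom. Funct. Anal. 10 (2000), 266--306.

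\bibitem{DT} G. David, T. Toro, \emph{Reifenberg flat metric spaces, snowballs, and embeddings}, Math. Ann. 315 (1999), 641--710.

\bibitem{FM} B. Farb, D. Margalit, \emph{A Primer on Mapping Class Groups}, Princeton University Press, 2012.

\bibitem{Guth} L. Guth, \emph{The width-volume inequality}, Geom. Funct. Anal. 17 (2007), 1139--1179.

\bibitem{Hirsch} M. W. Hirsch, \emph{Differential Topology}, Springer, 1976.

\bibitem{Kuiper} N. H. Kuiper, \emph{On $C^1$-isometric imbeddings I, II}, Indag. Math. 17 (1955), 545--556, 683--689.

\bibitem{NN} A. Naor, O. Neiman, \emph{Assouad's theorem with dimension independent of the snowflaking}, Rev. Mat. Iberoam. 28 (2012), 1123--1142.

\bibitem{Nash} J. Nash, \emph{$C^1$ isometric imbeddings}, Ann. of Math. 60 (1954), 383--396.

\bibitem{Ostrand} P. A. Ostrand, \emph{Dimension of metric spaces and Hilbert's problem 13}, Bull. Amer. Math. Soc. 71 (1965), 619--622.

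\bibitem{Ryoo} S. Ryoo, \emph{Embedding snowflakes of Carnot groups into bounded dimensional Euclidean spaces with optimal distortion}, J. Funct. Anal. 282 (2022).

\bibitem{Shchepin} E. V. Shchepin, \emph{On space-filling surfaces}, arXiv:2610.36766.

\bibitem{Stong} R. Stong, \emph{Mapping $\Z^r$ into $\Z^s$ with maximal contraction}, Discrete Comput. Geom. 20 (1998), 131--138.

\bibitem{Tao} T. Tao, \emph{Embedding the Heisenberg group into a bounded-dimensional Euclidean space with optimal distortion}, Rev. Mat. Iberoam. 37 (2021), 1--44.

\bibitem{WY} S. Wenger, R. Young, \emph{Constructing H\"older maps to Carnot groups}, arXiv:1810.02700.

\end{thebibliography}

\end{document}
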